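\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*}

\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Zcal}{\mathcal Z}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{var}
\newcommand{\norm}[1]{\lVert #1\rVert}

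\title[Arbitrary Banach spaces as Calkin algebras]
{Arbitrary Banach Spaces as Calkin Algebras and Square-Zero Radicals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any real or complex Banach space $E$, we construct a Banach space $X$
whose Calkin algebra $\Bcal(X)/\Kcal(X)$ is isomorphic to the unitization of
$E$ with zero multiplication. Its radical is isometric to $E$. It follows that
every nonzero Banach space is isomorphic to a Calkin algebra. No duality,
separability or additional set-theoretic hypothesis is needed. More generally,
every complex unital Banach algebra whose radical has square zero and finite
codimension is a Calkin algebra. The proof combines a separable space, whose
operators can be classified with coefficients in an arbitrary Banach space,
with a transfinite extension governed by stationary sets.
\end{abstract}

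\maketitle
\tableofcontents

\section{Introduction}

The Calkin algebra of a Banach space $X$ is the quotient
\[ \Cal(X)=\Bcal(X)/\Kcal(X) \]
of the bounded operators by the compact ones. The scalar field $\K$ is
$\mathbb R$ or $\mathbb C$, and $\N=\{1,2,\ldots\}$.

This paper determines which Banach spaces are isomorphic to Calkin algebras.
Liu and Shen \cite{LS1} proved that the nonzero duals of separable spaces are.
We show that there is no restriction at all. For a Banach space $E$, let
$\K\ltimes E$ be the algebra $\K\oplus E$ with the product
\[ (\mu,v)(\mu',v')=(\mu\mu',\ \mu v'+\mu'v). \]

\begin{theorem}[Arbitrary radicals]\label{thm:local}
For every Banach space $E$ there is a Banach space $X_E$ such that
$\Cal(X_E)\simeq\K\ltimes E$ as Banach algebras. The Jacobson radical of
$\Cal(X_E)$ is isometric to $E$.
\end{theorem}

Taking for $E$ a closed hyperplane of a given space, we obtain the following.

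\begin{corollary}[Banach-space universality]\label{cor:univ}
Every nonzero Banach space is isomorphic, as a Banach space, to a commutative
Calkin algebra.
\end{corollary}

Isomorphism cannot be replaced by isometry here. The unit of a Calkin algebra
is an extreme point of its unit ball, and the ball of $c_0$ has no extreme
points.

Theorem~\ref{thm:local} is the case $d=1$ of a result which prescribes all the
operators between finitely many spaces.

\begin{theorem}[Square-zero realization]\label{thm:main}
Let $d\in\N$ and let $E_{ij}$, $1\le i,j\le d$, be arbitrary Banach spaces.
There are infinite-dimensional Banach spaces $X_1,\ldots,X_d$ and linear
isometries
\[ \Theta_{ij}:E_{ij}\longrightarrow\Bcal(X_i,X_j)/\Kcal(X_i,X_j) \]
such that
\begin{align*}
\Cal(X_i)&=\K[I_{X_i}]\oplus\Theta_{ii}(E_{ii}),\\
\Bcal(X_i,X_j)/\Kcal(X_i,X_j)&=\Theta_{ij}(E_{ij})\qquad(i\ne j),
\end{align*}
and all products $\Theta_{jk}(w)\Theta_{ij}(v)$ are zero.
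\end{theorem}

With $d=2$ and only $E_{12}$ nonzero, this gives the triangular algebra of
\cite{LS1} with an arbitrary Banach space in its corner. The case in which the
$E_{ij}$ are duals of separable spaces, placed on the edges of a finite
directed graph, is proposed as a problem in \cite[Subsection~10.3]{LS1}.
We record two further consequences.

\begin{corollary}[Algebras with square-zero radical]\label{cor:alg}
Let $A$ be a unital Banach algebra with a closed ideal $R$ such that
$R^2=\{0\}$ and $A/R$ is a finite direct sum of full matrix algebras over $\K$.
Then $A$ is isomorphic to a Calkin algebra. In particular, this holds for every
complex unital Banach algebra whose radical has square zero and finite
codimension.
\end{corollary}

\begin{corollary}[Universal ideal quotients]\label{cor:ideals}
The lattice of proper closed ideals of $\Bcal(X_E)$ containing $\Kcal(X_E)$ is
isomorphic to the lattice of closed subspaces of $E$. For every infinite
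cardinal $\kappa$ there is a Banach space $X$ such that each Banach space of
density at most $\kappa$ is isometric to $\mathcal J/\Kcal(X)$ for a closed
ideal $\mathcal J$ of $\Bcal(X)$.
\end{corollary}

All these results are theorems of ZFC. The spaces that we obtain are
nonseparable, whereas those of \cite{LS1} are separable. This is unavoidable in
general, since the Calkin algebra of a separable space has at most continuum
many elements.

\subsection{The Argyros--Haydon construction and related work}

Gowers and Maurey \cite{GM} combined Schlumprecht's space \cite{Sch} with the
coding of Maurey and Rosenthal \cite{MR} to control operators modulo the
strictly singular ones. Argyros and Haydon \cite{AH} brought in the
Bourgain--Delbaen scheme \cite{BD} and obtained a space with Calkin algebra
$\K$. Later realizations include the algebras $\K[t]/(t^k)$ \cite{Tar}, a
three-dimensional triangular algebra \cite{KL}, and $C(K)$ for every compact
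metric space $K$ \cite{Mot}.

At the level of Banach spaces, Motakis, Puglisi and Tolias \cite{MPT} realized
the nonreflexive spaces with an unconditional basis. Motakis and
Pelczar-Barwacz \cite{MP} gave infinite-dimensional reflexive examples,
including $\ell_2$. The closest results to ours are those of Liu and Shen, who
treat duals of separable spaces in \cite{LS1} and bounded countable inverse
limits of finite-dimensional algebras in \cite{LS2}. The use of a nilpotent
corner to carry the prescribed space, and the derivation of
Corollary~\ref{cor:ideals}, follow \cite{LS1}. Spaces such as $c_0(\Gamma)$
with $\Gamma$ uncountable, $\ell_\infty/c_0$, and Hilbert spaces of dimension
greater than the continuum are outside the scope of their theorems.

In the other direction, Horv\'ath and Kania \cite{HK} found unital Banach
algebras which are not Calkin algebras of separable spaces. Acuaviva and
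Acuaviva \cite{AA} found one which is not the Calkin algebra of any Banach
space. By Corollary~\ref{cor:univ}, an obstruction of the latter kind must
involve the multiplication.

\subsection{Endomorphism rings and stationary sets}

The transfinite part of our proof adapts two methods from algebra. One is to
control endomorphisms by distinguished submodules, as in Corner's work
\cite{Cor}. The other is Shelah's use of stationary sets and branches of a tree
to construct large rigid modules \cite{She1,She2}; see also \cite{CG}.
Set-theoretic constructions of nonseparable Banach spaces with few operators
appear in \cite{SS}, modulo operators with separable range, and in \cite{KSS}.
Here the control must be modulo compact operators. Our elementary extensions
are pushouts of the kind used by Pisier \cite{Pis}. The fact that small
attaching maps lead to the Schur property is due to Bourgain and Pisier
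\cite{BP}, and nonseparable systems of such extensions were studied by
L\'opez-Abad \cite{LA}.

\subsection{Outline}

Section~\ref{sec:prelim} reduces Theorem~\ref{thm:main} to two statements about
operators. We describe the rest of the proof for $d=1$.

Part~I constructs a space $P$ with a basis. For every $E$, an operator
$P\to E\widehat\otimes_\pi P$ which sends block sequences to asymptotically
block sequences is a compact perturbation of $x\mapsto v\otimes x$ for some
$v\in E$. The argument follows the pattern of rapidly increasing and dependent
sequences in \cite{GM,AH}. It uses a constraint on successive levels, in the
manner of \cite{OS,AM,Mot}. We impose this constraint on the vectors generating
the unit ball, and this takes the place of the Bourgain--Delbaen scheme in the
passage to compactness.

Part~II first extends a given space so that the kernel of a given quotient map
has no operators other than scalar-plus-compact ones. We apply this to a space
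built from $E\widehat\otimes_\pi P$ and $\ell_1$-sums. In that space the
condition on block sequences holds automatically, and the maps
$x\mapsto v\otimes x$ lift, uniquely modulo compact operators. The radical
consists of these lifts composed with a quotient map onto $P$.

\section{Preliminaries and corner reduction}\label{sec:prelim}

Operators are bounded and linear. A \emph{metric surjection} maps the open unit
ball onto the open unit ball. We call a sequence \emph{compact} if its range is
relatively compact, and write $y_n\equiv y_n'$ if $(y_n-y_n')$ is compact.
Compact sets lift through quotient maps. Hence a bounded sequence $(y_n)$ which
is compact modulo a closed subspace $W$ satisfies $y_n\equiv u_n$ for some
bounded sequence $(u_n)$ in $W$.

A bounded sequence $(u_n)$ in an $\ell_1$-sum indexed by $T$ is \emph{tight}
if for every $\varepsilon>0$ there is a finite $\Lambda\subseteq T$ with
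$\sum_{\tau\notin\Lambda}\norm{u_n(\tau)}<\varepsilon$ for all $n$. Compact
sequences are tight. An $\ell_1$-sum of finite-dimensional spaces has the Schur
property. The symbol $\Ex$ denotes the average over
$\omega=(\omega_p)\in\{-1,1\}^M$.

\begin{proposition}\label{prop:reduction}
For $1\le i\le d$, let $Q_i:X_i\to P_i$ be a metric surjection onto an
infinite-dimensional space, and let $J_{i,n}:P_i\to X_i$ be contractions with
$Q_iJ_{i,n}p\to p$ for every $p\in P_i$. Assume the following for all $i,j$.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item Every operator $\ker Q_i\to X_j$ is compact if $i\ne j$, and is a
multiple of the inclusion plus a compact operator if $i=j$.
\item The space $\Bcal(P_i,X_j)/\Kcal(P_i,X_j)$ is isometric to $E_{ij}$, and
each of its classes contains an operator $T$ with $Q_jT=0$.
\end{enumerate}
Then $X_1,\ldots,X_d$ satisfy the conclusion of Theorem~\ref{thm:main}.
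\end{proposition}

\begin{proof}
Define $\Theta_{ij}([T])=[TQ_i]$, and fix a free ultrafilter $\mathfrak U$ on
$\N$. If $K:X_i\to X_j$ is compact, then $K'p=\lim_{\mathfrak U}KJ_{i,n}p$
defines a compact operator with $\norm{T-K'}\le\norm{TQ_i-K}$. Thus
$\Theta_{ij}$ is isometric. The products vanish by (C2). In particular,
$[I_{X_i}]$ is not in the range of $\Theta_{ii}$.

Let $S:X_i\to X_j$. Subtracting a scalar when $i=j$, we may assume by (C1) that
$S$ is compact on $\ker Q_i$. For $\norm x\le1$, the distance from
$x-J_{i,n}Q_ix$ to the ball of radius $3$ in $\ker Q_i$ tends to zero. Hence
\[ Kx=\lim_{\mathfrak U}S(x-J_{i,n}Q_ix) \]
exists in norm and defines a compact operator. It agrees with $S$ on
$\ker Q_i$, so $S-K=TQ_i$ for some operator $T:P_i\to X_j$.
\end{proof}

\part{The separable source spaces}

\section{Atoms and variation estimates}

\subsection{Parameters and atoms}

Put $m_0=n_0=1$. For $h\ge1$, define
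\[ L_h=h+5m_{h-1},\qquad m_h=2^hL_h,\qquad t_h=(4n_{h-1})^6, \]
and choose an even integer $n_h\ge\max\{t_h,m_h\}$ so large that
$\eta_h=\log m_h/\log n_h$ satisfies $\eta_h\le1/6$ and $t_h^{\eta_h}\le2$.
For an integer $t\in[t_h,n_h]$, the number $\theta=t^{\eta_h-1}$ satisfies
\begin{equation}\label{eq:theta}
\theta t\le m_h,\qquad \theta\le2^{-h},\qquad 2n_{h-1}\theta\le1,\qquad
\theta t^{2/3}\le\tfrac14 .
\end{equation}
For $t=n_h$ it equals $m_h/n_h$.

Let $(e_n)$ be the unit vector basis of $c_{00}$. We write $x<y$ if
$\max\supp x<\min\supp y$, and $Ix$ for the restriction of $x$ to an interval
$I$. Partition $\N$ into infinite sets $\mathcal G_i,\mathcal C_i$,
$1\le i\le d$. They contain the generic and the coded levels of the $i$th
space. Fix $i$ for the rest of this section.

Consider the countable set of nonzero vectors in $c_{00}$ whose nonzero entries
are finite, possibly empty, products of the numbers $\theta$. Choose an
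injection $\sigma$ which assigns to each $q\in\mathcal C_i$ and each finite,
possibly empty, sequence $x_1<\cdots<x_r$ of these vectors a level
\[ \sigma(q;x_1,\ldots,x_r)\in\mathcal G_i \]
greater than $n_q$ and than $\max\supp x_r$.

\begin{definition}\label{def:atoms}
The \emph{atoms} and their \emph{levels} are generated by the following rules.
Each $e_n$ is an atom of level $\infty$. Let $h\in\mathcal G_i\cup\mathcal C_i$.
An \emph{$h$-chain} is a sequence $x_1<\cdots<x_r$ of atoms of levels
$h_1,\ldots,h_r>h$ such that $h_{p+1}>\max\supp x_p$ for $p<r$. If
$h\in\mathcal C_i$, we also require
\[ h_p=\sigma(h;x_1,\ldots,x_{p-1})\qquad(1\le p\le r). \]
Given an $h$-chain, an integer $t\in[t_h,n_h]$, and an interval $I$ such that
$Ix_p\ne0$ for at least one and at most $t$ indices $p$, the vector
\[ t^{\eta_h-1}I(x_1+\cdots+x_r) \]
is an atom of level $h$. Its \emph{children} are the nonzero vectors $Ix_p$.
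\end{definition}

An atom is always considered together with one such representation. A nonzero
restriction of an atom to an interval is an atom of the same level. In
particular, the child $Ix_p$ is an atom of level $h_p$.

Let $P_i$ be the completion of $c_{00}$ under the gauge of the absolutely
convex hull of the atoms. The entries of an atom lie in $[0,1]$. Thus
$\norm x_\infty\le\norm x\le\norm x_1$, and $(e_n)$ is a normalized basis whose
interval projections are contractive. A seminorm bounded by $M$ on the atoms is
bounded by $M\norm\cdot$.

\subsection{Variation estimates}

For every $h\in\N$, put
\[ \var_h(x)=\sup\Bigl\{\sum_{l=1}^{n}\norm{I_lx}:
n\le n_h,\ I_1<\cdots<I_n\text{ intervals}\Bigr\}. \]

\begin{lemma}\label{lem:var}
The following hold in $P_i$.
\begin{enumerate}
\item $\bigl(\sum_l\norm{I_lx}^{3/2}\bigr)^{2/3}\le4\norm x$ for successive
intervals $I_l$.
\item $\var_h(x)\le5$ if $x$ is an atom of level greater than $h$.
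\item Let $\psi\le\var_h$ be a seminorm, and let $M$ be its supremum on the
atoms. Then $\psi(x)\le L_h+2^{-g}M$ for every atom $x$ of level $g<h$. If
$\psi\le C$ on the atoms of level $h$, then $M\le\max\{C,2L_h\}$.
\item $\var_h\le5m_h\norm\cdot$. If $h\notin\mathcal G_i\cup\mathcal C_i$, then
$\var_h\le2L_h\norm\cdot$.
\item $\var_h(x)\le5m_h\,2^{1-\min\{g,h\}}$ if $x$ is an atom of level
$g\ne h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=\theta\sum_py_p$ be an atom of finite level $g$, where
$\theta=t^{\eta_g-1}$ and the $y_p$ are its children. A sum of $k$ consecutive
children has norm at most $2k^{1-\eta_g}$. Indeed, it is $k^{1-\eta_g}$ times
an atom if $k\ge t_g$, and $k\le2k^{1-\eta_g}$ if $k<t_g$. Let
$I_1<\cdots<I_n$, and let $k_l$ be the number of children supported in $I_l$.
Then $\sum_lk_l\le t$ and
\begin{equation}\label{eq:pieces}
\norm{I_lx}\le2(k_l/t)^{1-\eta_g}+\theta\sum\nolimits'_p\norm{I_ly_p},
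\end{equation}
where the last sum is over the at most two children cut by $I_l$.

(1) For fixed $n$, let $C\le n$ be the supremum of the left side over all atoms
and all families of $n$ intervals. Since $\frac32(1-\eta_g)\ge1$,
\eqref{eq:pieces} and \eqref{eq:theta} bound the left side at $x$ by
$2+2\theta t^{2/3}C\le2+C/2$. At a unit vector it is at most $1$. Hence
$C\le4$.

(2) If $g>h$, then $n\le n_{g-1}\le t_g$. By \eqref{eq:pieces} and H\"older's
inequality, $\sum_l\norm{I_lx}\le2n^{\eta_g}+2n\theta\le5$. The case of level
$\infty$ is clear.

(3) Note that $M\le n_h$. Let $g<h$, and let $y_{p_0}$ be the last child of
level at most $h$, if there is one. By the chain condition, the children before
it are supported in $[1,h]$, so they contribute at most $h$ to $\psi(x)$. The
child $y_{p_0}$ contributes at most $\theta M\le2^{-g}M$. By (2), the remaining
children contribute at most $5\theta t\le5m_{h-1}$. This is the first
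assertion. It gives $M\le\max\{5,C,L_h+M/2\}$, and the second follows.

(4) The children of an atom of level $h$ have levels greater than $h$. By (2),
$\var_h\le5m_h$ on such atoms. If $h\notin\mathcal G_i\cup\mathcal C_i$, there
are no such atoms. Now apply (3).

(5) For $g>h$, use (2) and $m_h\ge2^h$. For $g<h$, (3) and (4) give
$\var_h(x)\le L_h+5m_h2^{-g}\le5m_h2^{1-g}$.
\end{proof}

\subsection{Shrinking and a compactness test}

A \emph{rapidly increasing sequence} (RIS) is a sequence of atoms
$x_1<x_2<\cdots$ in which the level of $x_{n+1}$ exceeds $\max\supp x_n$ for
every $n$. Subsequences of a RIS are RISs. If $h\in\mathcal G_i$, the sum of
any $n_h$ sufficiently late terms of a RIS, multiplied by $m_h/n_h$, is an atom
of level $h$.

\begin{proposition}\label{prop:test}
Let $R$ be an operator from $P_i$ to a Banach space, and suppose that
$Rx_n\to0$ for every RIS $(x_n)$. Then $R$ is compact. Moreover, every bounded
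block sequence in $P_i$ is weakly null.
\end{proposition}

\begin{proof}
Let $\rho_N$ be the supremum of $\norm{Rx}$ over the atoms supported after $N$
and of level greater than $N$. Then $\rho_N\to0$, since otherwise we could
select a RIS violating the hypothesis. Let $\rho_N'$ be the norm of $R$ on the
vectors supported after $N$. It is the supremum of $\norm{Rx}$ over the atoms
supported there.

Let $N\ge N_0$ and let $x$ be an atom supported after $N$. If its level exceeds
$N_0$, then $\norm{Rx}\le\rho_{N_0}$. Otherwise, all its children except
possibly the first have level greater than $N$, and \eqref{eq:theta} gives
$\norm{Rx}\le\rho_N'/2+m_{N_0}\rho_N$. Thus
\[ \rho_N'\le\max\{\rho_{N_0},\,2m_{N_0}\rho_N\}. \]
It follows that $\rho_N'\to0$, and $R$ is compact.

Let $\varphi\in P_i^*$. If $\varphi(x_n)\to\mu$ along a RIS, then
$m_h|\mu|\le\norm\varphi$ for every $h\in\mathcal G_i$, so $\mu=0$. The first
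part therefore applies to $R=\varphi$. The conclusion $\rho_N'\to0$ says that
the basis is shrinking.
\end{proof}

\section{Dependent sequences with arbitrary coefficients}

For a Banach space $E$, put $P_k(E)=E\widehat\otimes_\pi P_k$. Its elements $u$
have coordinates $u(n)\in E$, the finitely supported elements are dense, and
the interval projections are contractive. Its dual is $\Bcal(P_k,E^*)$, with
$\langle A,v\otimes x\rangle=(Ax)(v)$. By convexity, parts (1) and (4) of
Lemma~\ref{lem:var} hold in $P_k(E)$.

\begin{definition}
Let $G$ be a Banach space containing $P_k(E)$ isometrically. An operator
$S:P_i\to G$ is \emph{blocked} if, for every bounded block sequence $(z_n)$ and
every $N$, the distance from $Sz_n$ to the elements of $P_k(E)$ supported after
$N$ tends to zero.
\end{definition}

Suppose that $S$ is blocked. Given $N$ and $\varepsilon>0$, each sufficiently
late term $z$ of a bounded block sequence has an \emph{$\varepsilon$-window}
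after $N$. By this we mean a finite interval $I_z$ after $N$ and a vector
$u_z\in P_k(E)$ such that $z$ and $u_z$ are supported in $I_z$ and
$\norm{Sz-u_z}<\varepsilon$.

\begin{lemma}[Local orbits]\label{lem:pairs}
Let $S:P_i\to G\supseteq P_i(E)$ be blocked, let $(x_n)$ be a RIS, and put
$z_n=x_{2n-1}+x_{2n}$. Then $\dist(Sz_n,E\otimes z_n)\to0$.
\end{lemma}

\begin{proof}
Otherwise, after discarding some pairs, all these distances exceed some
$2\varepsilon>0$. Fix $q\in\mathcal C_i$.

\emph{Exact pairs.} Let $h\in\mathcal G_i$. Choose $n_h/2$ of the vectors
$z=z_n$, made of atoms of level greater than $h$, with successive
$\min\{\varepsilon,(m_hm_q)^{-1}\}$-windows $(I_z,u_z)$. They can be chosen as
far out as we wish. Since $\dist(u_z,E\otimes z)>\varepsilon$, there are
contractions $A_z:P_i\to E^*$ with
\[ A_z=A_zI_z,\qquad A_zz=0,\qquad \langle A_z,u_z\rangle\ge\varepsilon. \]
Put
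\[ y=\frac{m_h}{n_h}\sum_zz,\qquad u=\frac{m_h}{n_h}\sum_zu_z,\qquad
A=\frac1{5m_h}\sum_zA_z, \]
and let $I$ be the smallest interval containing the windows. Then $y$ is an
atom of level $h$, and
\begin{equation}\label{eq:exact}
\norm{Sy-u}\le\frac1{m_q},\qquad Ay=0,\qquad
\langle A,u\rangle\ge\frac\varepsilon{10},\qquad
\norm{Ax}\le\frac{\var_h(Ix)}{5m_h}\quad(x\in P_i).
\end{equation}

\emph{The dependent sequence.} Repeat this $n_q$ times, obtaining
$(y_r,u_r,A_r,I_r)$ with $I_1<\cdots<I_{n_q}$ and with levels
$h_r=\sigma(q;y_1,\ldots,y_{r-1})$. Define
$\psi(x)=\sum_r\norm{A_rx}$. By Lemma~\ref{lem:var}(4),
$\norm{A_rx}\le\norm{I_rx}$. Hence $\psi\le\var_q$.

Let $x=\theta I(y_1'+y_2'+\cdots)$ be an atom of level $q$, where $y_p'$ has
level $h_p'$. At most $n_q^2$ of the terms $\norm{A_rIy_p'}$ are nonzero, and
each is at most $1$. All the levels $h_r,h_p'$ exceed $n_q$. If $h_r\ne h_p'$,
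then \eqref{eq:exact} and Lemma~\ref{lem:var}(5) give
\[ \norm{A_rIy_p'}\le2^{-n_q}\le n_q^{-2}. \]
If $h_r=h_p'$, injectivity of $\sigma$ gives $p=r$ and $y_s'=y_s$ for $s<r$.
Then $A_rIy_r'=0$, unless $r$ is the first index with $y_r'\ne y_r$ or $I$ cuts
$y_r'$. There are at most three such indices. Therefore
$\psi(x)\le4\theta\le2$, and Lemma~\ref{lem:var}(3) yields
\[ \Bigl\lVert\sum_rA_r\Bigr\rVert\le2L_q. \]

The vector $\bar y=(m_q/n_q)\sum_ry_r$ is an atom. The vector
$\bar u=(m_q/n_q)\sum_ru_r$ satisfies $\norm{S\bar y-\bar u}\le1$. Hence
\[ \frac{\varepsilon m_q}{10}\le\Bigl\langle\sum_rA_r,\bar u\Bigr\rangle
\le2L_q(\norm S+1). \]
Since $m_q=2^qL_q$, this fails for large $q$.
\end{proof}

\begin{theorem}[Classification with coefficients]\label{thm:source}
Let $E$ be any Banach space and let $S:P_i\to G\supseteq P_k(E)$ be blocked. If
$k\ne i$, then $S$ is compact. If $k=i$, there is $v\in E$ such that
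$x\mapsto Sx-v\otimes x$ is compact.
\end{theorem}

\begin{proof}
Let $k\ne i$, and suppose that $\norm{Sx_n}>2\varepsilon$ along a RIS. For
$h\in\mathcal G_i$, choose $n_h$ late terms $z$ of this RIS with successive
$\min\{\varepsilon,m_h^{-1}\}$-windows. The vector $u=(m_h/n_h)\sum_zu_z$ is
within $1$ of the image of an atom. By Lemma~\ref{lem:var}(4) in $P_k(E)$,
\[ \varepsilon m_h\le\var_h(u)\le2L_h(\norm S+1). \]
This fails for large $h$, so $S$ is compact by Proposition~\ref{prop:test}.

Let $k=i$. Choose $u_n\in P_i(E)$ with $\norm{Se_n-u_n}\to0$, and put
$v_n=u_n(n)$. Let $(x_n)$ be a RIS and let $\Lambda\subseteq\N$ be infinite.
Choose alternately terms $x_{p_r}$ and $e_{k_r}$, $k_r\in\Lambda$, with
successive $2^{-r}$-windows, so that $x_{p_1},e_{k_1},x_{p_2},e_{k_2},\ldots$
is a RIS. By Lemma~\ref{lem:pairs}, there are $w_r\in E$ with
\[ \norm{S(x_{p_r}+e_{k_r})-w_r\otimes(x_{p_r}+e_{k_r})}\longrightarrow0. \]
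Replace $Sx_{p_r}$ and $Se_{k_r}$ by their approximants and restrict to each of
the two windows. We obtain $\norm{Sx_{p_r}-w_r\otimes x_{p_r}}\to0$ and
$\norm{w_r-v_{k_r}}\to0$. Thus
\begin{equation}\label{eq:sync}
\norm{Sx_{p_r}-v_{k_r}\otimes x_{p_r}}\longrightarrow0.
\end{equation}

Apply this first with $(x_n)$ a subsequence of the basis. It shows that the
ranges of any two subsequences of $(v_n)$ are at distance zero. Hence $(v_n)$
has neither a separated subsequence nor two distinct cluster points, and it
converges to some $v\in E$. By \eqref{eq:sync}, every RIS has a subsequence on
which $Sx-v\otimes x$ tends to zero. Since subsequences of a RIS are RISs,
Proposition~\ref{prop:test} applies.
\end{proof}

\part{Rigid extensions and operator classification}

\section{Cell extensions and thin sequences}

\subsection{Scales and colours}

Fix numbers $3/2=s_1<r_1<s_2<r_2<\cdots<2$. There is an absolute constant $C_0$
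with the following property. If $3/2\le s\le2$ and
$v_1,\ldots,v_M\in\ell_s^k$, then there is $\Phi:\{-1,1\}^M\to\ell_s^k$ with
\begin{equation}\label{eq:rad}
\Ex\,\omega_p\Phi(\omega)=v_p\quad(p\le M),\qquad
\max_\omega\norm{\Phi(\omega)}\le C_0\Bigl(\sum_p\norm{v_p}^s\Bigr)^{1/s}.
\end{equation}
Indeed, let $s'\in[2,3]$ be the conjugate exponent. In $\ell_{s'}^k$ we have
$\sum_p\norm{y_p}^{s'}\le\Ex\norm{\sum_p\omega_py_p}^{s'}$. By Kahane's
inequality, the functional $\sum_p\omega_py_p\mapsto\sum_p\langle v_p,y_p\rangle$
on a subspace of $L_1(\ell_{s'}^k)$ has norm at most the right side of
\eqref{eq:rad}. A Hahn--Banach extension of it is the required $\Phi$.

Put $M_0=1$. Choose integers $M_1<M_2<\cdots$ so large that, with
$w_l=M_l^{-1/r_l}$,
\begin{equation}\label{eq:scales}
w_lM_l^{1/s_l}\ge l,\qquad C_0w_lM_l^{1/s_{l+1}}\le\tfrac12,\qquad
C_0w_lM_{l-1}M_l^{1/2}\le\tfrac12 .
\end{equation}
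Let $N_0=\K$ and $N_l=\ell_{s_l}^{M_l}$ for $l\ge1$.

\begin{lemma}\label{lem:incomp}
Let $l\ge1$, $k\ge0$ and $k\ne l$. If $v_1,\ldots,v_{M_l}$ lie in the unit ball
of $N_k$, there is $\Phi:\{-1,1\}^{M_l}\to N_k$, bounded by $1/2$, with
$\Ex\,\omega_p\Phi(\omega)=w_lv_p$ for every $p$.
\end{lemma}

\begin{proof}
For $k>l$, use \eqref{eq:rad} with $s=s_k\ge s_{l+1}$. For $k<l$, use it with
$s=2$ and note that $\norm\cdot_2\le\norm\cdot_{N_k}\le M_{l-1}\norm\cdot_2$.
\end{proof}

We call the integers $l\ge1$ \emph{scales}, and partition them into $4d$
infinite sets called \emph{colours}.

\begin{definition}
Let $c$ be a colour. A bounded sequence $(y_n)$ in a Banach space $Z$ is
\emph{$c$-thin} if
\[ \sup\Bigl\{\frac1{M_l}\sum_{p=1}^{M_l}|(gy_{k_p})_p|:
k_1<\cdots<k_{M_l},\ g:Z\to N_l,\ \norm g\le1\Bigr\} \]
tends to zero as $l\to\infty$ in $c$. It is \emph{thin} if it is $c$-thin for
some $c$.
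\end{definition}

The $c$-thin sequences form a linear space, and operators preserve them. For a
constant sequence $y$ the supremum is at most $M_l^{-1/2}\norm y$. Using finite
nets, we see that compact sequences are $c$-thin.

\begin{lemma}\label{lem:tight}
A thin sequence in an $\ell_1$-sum is tight. A thin sequence in $P_k(E)$ has
uniformly small tails.
\end{lemma}

\begin{proof}
Otherwise there are $\varepsilon>0$, indices $k_1<k_2<\cdots$, and disjoint
finite sets $I_p$ such that $\norm{I_py_{k_p}}\ge\varepsilon$. In the second
case the $I_p$ are successive intervals. Let $\varphi_p$ be a norm-one
functional norming $I_py_{k_p}$. The map
$y\mapsto(\varphi_p(I_py))_{p\le M_l}$ into $N_l$ has norm at most $4$, by
Lemma~\ref{lem:var}(1) in the second case. So the supremum in the definition is
at least $\varepsilon/4$ for every $l$.
\end{proof}

\subsection{Complexes}

A \emph{complex} over a Banach space $B$ is a vector space $V\supseteq B$
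obtained by adjoining a well-ordered family of \emph{cells}. At each stage, the
\emph{ball} is the absolutely convex hull of the unit ball of $B$ and the
generators adjoined so far. There are two kinds of cell.
\begin{itemize}[leftmargin=*]
\item A \emph{free cell} consists of one new, linearly independent generator.
\item A \emph{cell of scale $l$} is attached along vectors
$v_1,\ldots,v_{M_l}$ of the current ball. It consists of generators
$F(\omega)$, $\omega\in\{-1,1\}^{M_l}$, subject only to the relations
\begin{equation}\label{eq:cell}
\Ex\,\omega_pF(\omega)=w_lv_p\qquad(p\le M_l).
\end{equation}
Its colour is the colour containing $l$.
\end{itemize}
For each attaching vector we fix an expression as a finite absolutely convex
combination. A \emph{subcomplex} is the span of $B$ and a family of cells which
contains all the cells used in the expressions attached to its members. By
well-foundedness, every vector lies in a subcomplex with finitely many cells.
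A linear map on $V$ is specified by its restriction to $B$ and by values on the
generators which respect \eqref{eq:cell}. Transfinite recursion and
Lemma~\ref{lem:incomp} give the following.

\begin{lemma}[Extension with decay]\label{lem:ext}
Let $V_0$ be a subcomplex of $V$ and let $k\ge0$. Suppose that no cell outside
$V_0$ has scale $k$. A linear map $V_0\to N_k$ bounded by $C$ on the ball of
$V_0$ has an extension to $V$ which is bounded by $C/2$ on all the remaining
generators.
\end{lemma}

The case $k=0$ is always available. It shows that the gauge of the ball is a
norm on $V$, and that $B$ and all subcomplexes are isometrically embedded. The
completion of $V$ is called a \emph{completed complex}. Its quotient by $B$ is
a completed complex over $\{0\}$.

\begin{lemma}\label{lem:schur}
A completed complex over $\{0\}$ has the Schur property. If it has no cell of
colour $c$, then its $c$-thin sequences are compact.
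\end{lemma}

\begin{proof}
Let $(y_n)$ be bounded and not compact. After adding a null sequence, we may
assume that it lies in $V$. There is $\varepsilon>0$ such that, for each
finite-dimensional subspace, infinitely many $y_n$ are at distance greater than
$\varepsilon$ from it. Choose $k_1<k_2<\cdots$, finite subcomplexes
$\{0\}=V_0\subseteq V_1\subseteq\cdots$ with $y_{k_p}\in V_p$, and norm-one
functionals $\varphi_p$ on $V_p$ such that
\[ \varphi_p|_{V_{p-1}}=0,\qquad|\varphi_p(y_{k_p})|>\varepsilon. \]

Suppose that there is no cell of scale $l$. We define $g:V_p\to N_l$ with
$\norm g\le2$ by induction on $p\le M_l$. Extend $g$ from $V_{p-1}$ to $V_p$ by
Lemma~\ref{lem:ext}, so that it is bounded by $1$ on the new generators. Then
add $\pm\varphi_p$ to its $p$th coordinate, with the sign chosen to make
$|(gy_{k_p})_p|>\varepsilon$. Finally extend $g$ to $V$. If no cell has colour
$c$, this shows that $(y_n)$ is not $c$-thin.

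The same induction, with values in $N_0$ and with infinitely many steps, gives
a bounded functional $g$ with $|g(y_{k_p})|>\varepsilon$ for all $p$. So
$(y_n)$ is not weakly null.
\end{proof}

\section{The transfinite recursion}

In this section we select four colours and denote them by $1,2,3,4$.

\begin{theorem}[Rigid extension]\label{thm:hull}
Let $B$ be a Banach space in which all thin sequences are compact, and let
$Q:B\to P$ be a metric surjection. There are a Banach space $X$ containing $B$
isometrically and a contractive extension $Q:X\to P$ with the following
properties, where $X^\circ$ is the kernel of $Q$ in $X$.
\begin{enumerate}
\item $X/B$ has the Schur property.
\item Every bounded sequence in $X^\circ$ is the sum of a $1$-thin and a
$3$-thin sequence in $X^\circ$.
\item If $c$ is not one of the four colours, every $c$-thin sequence in $X$ is
compact.
\item Every operator $X^\circ\to X$ is a multiple of the inclusion plus a
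compact operator.
\end{enumerate}
\end{theorem}

\subsection{Ladders and labels}

Let $\kappa=\max\{|B|,2\}^{\aleph_0}$ and $\lambda=\kappa^+$. We use two
standard facts \cite[Chapter~8]{Jech}. The ordinals below $\lambda$ of
cofinality $\aleph_0$ can be partitioned into $\lambda$ stationary sets. Also,
the ordinals closed under a given function $\lambda\to\lambda$ form a closed
unbounded set.

A \emph{ladder} is a strictly increasing sequence $\tau=(\tau_n)_{n\in\N}$ in
$\lambda$. Its \emph{height} is $\sup_n\tau_n$. Let $T$ be the set of all
ladders.

\begin{construction}\label{con:X}
We build a complex over $B$ in stages $\delta<\lambda$, and call $\delta$ the
\emph{height} of the cells adjoined at stage $\delta$. Let $X_\delta$ be the
completion of the subcomplex of cells of height less than $\delta$. We extend
$Q$ by zero on all generators. This is consistent because all attaching vectors
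will lie in its kernel.

At stage $\delta$, first adjoin a free generator $b_{\nu,\delta}$ for every
finite, possibly empty, increasing sequence $\nu$ of ordinals below $\delta$.
For a ladder $\tau$ and $n\in\N$, put
\[ f_{\tau,n}=\tfrac12\bigl(b_{\nu,\tau_{2n-1}}-b_{\nu,\tau_{2n}}\bigr),
\qquad\text{where }\nu=(\tau_1,\ldots,\tau_{2n-2}). \]
If $\delta$ has cofinality $\aleph_0$, it carries a \emph{label}
$(x_n^\delta)$, specified below. This is a sequence in $\ker Q$ and in the ball
of the complex built before stage $\delta$. For each ladder $\tau$ of height
$\delta$, adjoin free generators $a_{\tau,n}$, $n\in\N$, and put
\[ z^c_{\tau,n}=\tfrac12a_{\tau,n}+o^c_{\tau,n}\qquad(c=1,2,3,4), \]
where
\[ o^1_{\tau,n}=0,\qquad o^2_{\tau,n}=\tfrac18f_{\tau,n},\qquad
o^3_{\tau,n}=\tfrac18x_n^\delta,\qquad
o^4_{\tau,n}=\tfrac18(x_n^\delta+f_{\tau,n}). \]
Then, for each $c$, each scale $l$ of colour $c$, and all
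$k_1<\cdots<k_{M_l}$, attach a cell of scale $l$ along
$(z^c_{\tau,k_p})_{p\le M_l}$.

Since $\kappa^{\aleph_0}=\kappa$, we have $|X_\gamma|\le\kappa$ for every
$\gamma<\lambda$. Split the ordinals of cofinality $\aleph_0$ into stationary
sets indexed by $\lambda\times\kappa$. Once the complex below $\gamma$ is
built, enumerate in type $\kappa$, allowing repetitions, the sequences in its
ball which lie in $\ker Q$. Use the $\xi$th of them as the label of each
$\delta>\gamma$ in the set indexed by $(\gamma,\xi)$. The other labels are
zero.
\end{construction}

Let $X$ be the completed complex. It is the union of the spaces $X_\gamma$. Let
$U$ be the intersection of the uncompleted ball with $\ker Q$. Every sequence
in $U$ is the label of a stationary set of ordinals. The set $U$ is dense in
the unit ball of $X^\circ$, because a small value of $Q$ can be removed by
subtracting a small vector of $B$.

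Let $H_\gamma$ be the closed span of the $b_{\nu,\alpha}$ with
$\alpha\ge\gamma$, and put $H=H_0$. These generators form an isometric
$\ell_1$-basis of $H$, and $X_\gamma+H=X_\gamma\oplus_1H_\gamma$. For distinct
ladders $\tau,\tau'$, the supports of $f_{\tau,m}$ and $f_{\tau',m'}$ meet for
only finitely many pairs $(m,m')$.

Part (1) of Theorem~\ref{thm:hull} follows from Lemma~\ref{lem:schur}. Each
sequence $(z^c_{\tau,n})_n$ is $c$-thin in $X^\circ$. Indeed, let $l$ have
colour $c$ and let $g:X^\circ\to N_l$ be a contraction. By \eqref{eq:cell}, for
suitable unimodular scalars $\mu_p$,
\[ w_l\sum_p|(gz^c_{\tau,k_p})_p|
=\Ex\sum_p\omega_p\mu_p(gF(\omega))_p\le M_l^{1-1/s_l}. \]
By \eqref{eq:scales}, the average in the definition of thinness is at most
$1/l$. Since $x_n^\delta=8(z^3_{\tau,n}-z^1_{\tau,n})$ and null sequences are
thin, part (2) follows.

\subsection{The position of thin sequences}

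For $c\le4$, let $Z^c$ be the following completed complex over $\{0\}$. It has
free generators $\zeta_n$, $n\in\N$, and a cell of each scale $l$ of colour $c$
along each increasing $M_l$-tuple of them. Put $\Zcal^c=\ell_1(T;Z^c)$, and
write $\zeta_{\tau,n}$ for $\zeta_n$ in the summand $\tau$. There is a
contraction
\[ \iota^c:\Zcal^c\to X,\qquad\iota^c\zeta_{\tau,n}=z^c_{\tau,n}, \]
which takes the other generators to the corresponding generators of $X$. The
closed span of the $\zeta_{\tau,n}$ is isometric to $\ell_1(T\times\N)$, and we
identify these two spaces. For any other colour $c$, put $\Zcal^c=\{0\}$.

\begin{lemma}\label{lem:position}
If $(y_n)$ is $c$-thin in $X$, then $y_n\equiv\iota^cu_n$ for a tight sequence
$(u_n)$ in $\Zcal^c$.
\end{lemma}

\begin{proof}
Let $l$ be zero or a scale of colour $c$, and let $g_0:B\oplus_1\Zcal^c\to N_l$
be a contraction. We claim that there is $g:X\to N_l$ with
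\begin{equation}\label{eq:factor}
\norm g\le4,\qquad g(y+\iota^cu)=g_0(y,u)\quad(y\in B,\ u\in\Zcal^c).
\end{equation}
Define $g$ by recursion. Use $g_0$ on $B$ and on the cells of colour $c$, use
zero on $H$, and use Lemma~\ref{lem:incomp} on the cells of other colours. If
$c\le4$, put
\begin{equation}\label{eq:correct}
g(a_{\tau,n})=2\bigl(g_0(0,\zeta_{\tau,n})-g(o^c_{\tau,n})\bigr).
\end{equation}
Otherwise put $g(a_{\tau,n})=0$. Since $4o^c_{\tau,n}$ belongs to the earlier
ball, the bound $4$ is preserved. Formula \eqref{eq:correct} ensures that the
relations of colour $c$ are respected. This proves the claim. Taking $l=0$, we
see that $(y,u)\mapsto y+\iota^cu$ is an isomorphism onto a closed subspace
$W$.

The quotient $X/W$ is a completed complex over $\{0\}$ with no cell of colour
$c$. It is obtained by setting $B$ and the generators of colour $c$ equal to
zero and, if $c\le4$, by replacing each $a_{\tau,n}$ with $-2o^c_{\tau,n}$.
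This last vector lies in the earlier ball, so the image of the ball is the ball
of the resulting complex.

By Lemma~\ref{lem:schur}, $(y_n)$ is compact modulo $W$. Thus
$y_n\equiv y_n'+\iota^cu_n$ with $(y_n',u_n)$ bounded in $B\oplus_1\Zcal^c$.
The right side is $c$-thin in $X$. By \eqref{eq:factor}, $(y_n',u_n)$ is
$c$-thin in $B\oplus_1\Zcal^c$. Hence $(y_n')$ is compact by hypothesis, and
$(u_n)$ is tight by Lemma~\ref{lem:tight}.
\end{proof}

This proves part (3) of Theorem~\ref{thm:hull}. For $u\in\Zcal^c$, let
$u_{\ge\delta}$ be its restriction to the ladders of height at least $\delta$.

\begin{lemma}\label{lem:paired}
Let $c\in\{1,3\}$, and let
$\Delta=\{(\xi,\xi):\xi\in\ell_1(T\times\N)\}\subseteq
\Zcal^c\oplus_1\Zcal^{c+1}$. For $\delta<\lambda$, $u\in\Zcal^c$ and
$u'\in\Zcal^{c+1}$,
\[ \dist\bigl((u_{\ge\delta},u'_{\ge\delta}),\Delta\bigr)
\le4\dist\bigl(\iota^{c+1}u'-\iota^cu,\ X_\delta+H\bigr). \]
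\end{lemma}

\begin{proof}
The left side equals $\varphi'(u')-\varphi(u)$ for functionals
$\varphi,\varphi'$ of norm at most one which agree on every $\zeta_{\tau,n}$
and vanish on the summands of height less than $\delta$. Define a functional
$g$ on $X$ as in the preceding proof. It is zero on $X_\delta+H$, it is given
by $\varphi$ and $\varphi'$ on the cells of colours $c$ and $c+1$, and
$g(a_{\tau,n})=2(\varphi(\zeta_{\tau,n})-g(o^c_{\tau,n}))$ for ladders of
height at least $\delta$. The relations of both colours are respected, because
$z^{c+1}_{\tau,n}-z^c_{\tau,n}\in H$. Thus $\norm g\le4$, $g\iota^c=\varphi$
and $g\iota^{c+1}=\varphi'$.
\end{proof}

\subsection{Choosing a ladder for an operator}

Fix an operator $S:X^\circ\to X$.

\begin{lemma}\label{lem:pigeon}
Let $\gamma<\lambda$, let $\nu$ be a finite increasing sequence below $\gamma$,
and let $\varepsilon>0$. There are $\gamma\le\alpha<\beta<\lambda$ such that
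$y=S(b_{\nu,\alpha}-b_{\nu,\beta})$ satisfies
\[ \dist(y,H_\gamma)\le2\dist(y,X_\gamma+H)+4\varepsilon. \]
\end{lemma}

\begin{proof}
Put $y_\alpha=Sb_{\nu,\alpha}$. For $A\subseteq[\gamma,\lambda)$, let $D(A)$ be
the diameter of $\{y_\alpha:\alpha\in A\}$ modulo $X_\gamma+H$. Let $D$ be the
infimum of $D(A)$ over the sets of cardinality $\lambda$. Choose such a set $A$
with $D(A)<D+\varepsilon$, and fix $\alpha_0\in A$. For $\alpha\in A$, choose
$v_\alpha\in X_\gamma$ with
\[ \dist(y_\alpha-y_{\alpha_0}-v_\alpha,H_\gamma)<D+\varepsilon. \]
Since $|X_\gamma|<\lambda$ and $\lambda$ is regular, $v_\alpha$ is constant on
a set $A'$ of cardinality $\lambda$. Since $D(A')\ge D$, there are
$\alpha<\beta$ in $A'$ with $\dist(y_\alpha-y_\beta,X_\gamma+H)>D-\varepsilon$.
On the other hand, $\dist(y_\alpha-y_\beta,H_\gamma)<2D+2\varepsilon$.
\end{proof}

\begin{proposition}[Local orbits]\label{prop:orbit}
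For every bounded sequence $(x_n)$ in $X^\circ$ there is a bounded sequence
$(\chi_n)$ in $\ell_1$ such that $Sx_n\equiv\sum_m\chi_n(m)x_m$.
\end{proposition}

\begin{proof}
Adding a null sequence to $(x_m)$ changes the map
$\chi\mapsto\sum_m\chi(m)x_m$ by a compact operator. We may therefore assume
that $(x_n)$ lies in $U$.

For each $(\nu,\gamma)$, fix a pair $(\alpha,\beta)$ given by
Lemma~\ref{lem:pigeon} with $\varepsilon=1/(|\nu|+1)$. There is a closed
unbounded set of limit ordinals $\delta$ with the following properties: all the
$Sx_n$ lie in $X_\delta$; the vector $Sb_{\nu,\alpha}$ lies in $X_\delta$
whenever $\alpha<\delta$; and the pair chosen for $(\nu,\gamma)$ lies below
$\delta$ whenever $\gamma<\delta$. Take such a $\delta$ with label $(x_n)$.

Choose ordinals $\gamma_n$ increasing to $\delta$ and a ladder $\rho$ of height
$\delta$ recursively. At step $n$, take $\gamma_n>\rho_{2n-2}$ and let
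$(\rho_{2n-1},\rho_{2n})$ be the pair chosen for
$((\rho_1,\ldots,\rho_{2n-2}),\gamma_n)$. With $f_n=f_{\rho,n}$, we have
\begin{equation}\label{eq:ladder}
Sf_n\in X_\delta,\qquad
\dist(Sf_n,H_{\gamma_n})\le2\dist(Sf_n,X_{\gamma_n}+H)+2/n.
\end{equation}
By Lemma~\ref{lem:position}, there are tight sequences $(u_n^c)$ with
$Sz^c_{\rho,n}\equiv\iota^cu_n^c$. Thus
\begin{equation}\label{eq:Sf}
\tfrac18Sf_n\equiv\iota^{c+1}u_n^{c+1}-\iota^cu_n^c\qquad(c=1,3).
\end{equation}

\emph{Step 1. The vectors $Sf_n$ approach $H$.} The right side of
\eqref{eq:Sf} is compact modulo $X_\delta+H$. By Lemma~\ref{lem:paired}, the
part of $(u_n^1,u_n^2)$ of height at least $\delta$ is compact modulo $\Delta$.
The map $(u,u')\mapsto\iota^2u'-\iota^1u$ takes $\Delta$ into $H$. Hence
\[ \tfrac18Sf_n\in y_n+k_n+H, \]
where $(k_n)$ is compact and $y_n$ is the image of the part of height less than
$\delta$. By tightness, $\sup_n\dist(y_n,X_\gamma)\to0$ as $\gamma$ increases
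to $\delta$. The compact sequence $(k_n)$ lies in $X_\delta+H$, so
$\sup_n\dist(k_n,X_\gamma+H)\to0$ as well. It follows that
$\dist(Sf_n,X_{\gamma_n}+H)\to0$. By \eqref{eq:ladder}, there are $p_n\in H$,
supported on generators with heights in $[\gamma_n,\delta)$, such that
$\norm{Sf_n-p_n}\to0$.

\emph{Step 2. Only ladders of height $\delta$ contribute.} Fix $c\in\{1,3\}$.
The right side of \eqref{eq:Sf} is now compact modulo $H$. By
Lemma~\ref{lem:paired}, applied with the ordinal $0$, there is a bounded
sequence $(\xi_n)$ in $\ell_1(T\times\N)$ with
$u_n^c\equiv\xi_n\equiv u_n^{c+1}$. It is tight with respect to $T$, and
\begin{equation}\label{eq:coeff}
\sum_{\tau,m}\xi_n(\tau,m)f_{\tau,m}=p_n+k_n'
\end{equation}
for a compact sequence $(k_n')$ in $H$.

Fix a ladder $\tau$ of height different from $\delta$, and let
$\varepsilon>0$. Choose a finite set $\Lambda\ni\tau$ of ladders outside which
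every $\xi_n$ has mass less than $\varepsilon$. Let $\Pi$ be the coordinate
projection of $H$ onto the supports of the $f_{\tau,m}$ with $m>m_0$. For large
$m_0$ we have
\[ \Pi f_{\tau',m}=0\quad(\tau'\in\Lambda\setminus\{\tau\},\ m\in\N),\qquad
\sup_n\norm{\Pi k_n'}<\varepsilon. \]
We also have $\Pi p_n=0$ for large $n$, provided $m_0$ is large. Indeed, the
supports in question lie below some $\gamma_n$ if $\tau$ has height less than
$\delta$, and above $\delta$ if it has greater height. Applying $\Pi$ to
\eqref{eq:coeff} gives
\[ \limsup_n\sum_{m>m_0}|\xi_n(\tau,m)|\le2\varepsilon. \]
So $(\xi_n(\tau,\cdot))_n$ is compact in $\ell_1$. By tightness, the
restriction of $(\xi_n)$ to all the ladders of height different from $\delta$
is compact. We discard it, and obtain $Sz^c_{\rho,n}\equiv\iota^c\xi_n^c$ with
$(\xi_n^c)$ bounded and supported on ladders of height $\delta$.

\emph{Step 3. Reading the label.} All these ladders have the label $(x_m)$.
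Therefore
\[ \tfrac18Sx_n=Sz^3_{\rho,n}-Sz^1_{\rho,n}\equiv
\tfrac12\sum_{\tau,m}(\xi_n^3-\xi_n^1)(\tau,m)\,a_{\tau,m}
+\tfrac18\sum_{\tau,m}\xi_n^3(\tau,m)\,x_m. \]
The vectors $Sx_n$ and $x_m$ lie in $X_\delta$, and the $a_{\tau,m}$ of height
$\delta$ form an isometric $\ell_1$-basis modulo $X_\delta$. Thus
$(\xi_n^3-\xi_n^1)$ is compact. Put $\chi_n(m)=\sum_\tau\xi_n^3(\tau,m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}\textup{(4)}]
Below, $G$ denotes a finite-dimensional subspace of $X$, and $L$ a closed
subspace of finite codimension in $X^\circ$. Given $G$, there is $L$ on which
$\norm x\le3\dist(x,G)$. Indeed, take the common kernel of finitely many
norm-one functionals which norm $G$ within a factor $2$. For $R:X^\circ\to X$,
put
\[ |R|=\inf_{G,L}\ \sup\{\dist(Rx,G):x\in L,\ \norm x\le1\}. \]
This is a seminorm, and the inclusion $J:X^\circ\to X$ satisfies $|J|\ge1/3$.
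If $|R|=0$, then $R$ is compact, since every bounded sequence has a subsequence
whose differences approach a given $L$.

Let $\varepsilon>0$. We claim that there are $G,L$ with
\begin{equation}\label{eq:locscalar}
\dist(Sx,G+\K x)\le\varepsilon\norm x\qquad(x\in L).
\end{equation}
Otherwise we can choose recursively unit vectors
$x_n\in\bigcap_{m<n}\ker\varphi_m$ and norm-one functionals $\varphi_n$ such
that $|\varphi_n(Sx_n)|>\varepsilon$ and $\varphi_n$ annihilates
$x_1,\ldots,x_n,Sx_1,\ldots,Sx_{n-1}$. Then $(Sx_n)$ is $\varepsilon$-separated
modulo the closed span of the $x_m$. This contradicts
Proposition~\ref{prop:orbit}.

Write $\bar x$ for the class of $x$ in $X/G$. Shrink $L$ so that
$\norm x\le3\norm{\bar x}$ on $L$. Fix a unit vector $x\in L$ and a norm-one
functional $\varphi$ on $X/G$ which norms $\bar x$. Let $y\in L$ be a unit
vector with $\varphi(\bar y)=0$. Let $\mu_x,\mu_y,\mu$ be scalars attaining the
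distance in \eqref{eq:locscalar} for $x$, $y$ and $x+y$. Then
\[ \norm{(\mu-\mu_x)\bar x+(\mu-\mu_y)\bar y}\le4\varepsilon. \]
Applying $\varphi$ gives $|\mu-\mu_x|\norm{\bar x}\le4\varepsilon$, and then
$|\mu-\mu_y|\norm{\bar y}\le8\varepsilon$. Hence
$|\mu_x-\mu_y|\le36\varepsilon$ for all such $y$, and
$|S-\mu_xJ|\le37\varepsilon$. Thus $\inf_\mu|S-\mu J|=0$. The infimum is
attained because $|J|>0$.
\end{proof}

\section{Operator classification and consequences}

\subsection{Lifting the coefficients}

Fix the spaces $E_{ij}$. Choose metric surjections
$q_{ij}:F_{ij}\to E_{ij}$ with $F_{ij}=\ell_1(\Gamma_{ij})$, and put
\[ Y_{ij}=\bigl\{(u,w)\in P_i(E_{ij})\oplus_\infty\ell_1(\N;F_{ij}):
q_{ij}w(n)=2^{-n}u(n)\text{ for all }n\bigr\}. \]
For $f\in F_{ij}$, define $T_f:P_i\to Y_{ij}$ by
\begin{equation}\label{eq:Tf}
T_fx=\bigl(q_{ij}f\otimes x,\ (2^{-n}x(n)f)_n\bigr).
\end{equation}
The map $f\mapsto T_f$ is linear and contractive. The second component of $T_f$
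is compact. Hence the class of $T_f$ modulo compact operators depends only on
$q_{ij}f$.

Let $\Omega_j$ be the $\ell_1$-sum of the subspaces
$\operatorname{span}\{e_1,\ldots,e_n\}$ of $P_j$, $n\in\N$, and put
\[ B_j=Y_{1j}\oplus_1\cdots\oplus_1Y_{dj}\oplus_1\Omega_j. \]
Let $Q_j:B_j\to P_j$ be zero on each $Y_{ij}$ and the summation map on
$\Omega_j$. It is a metric surjection. Let $J_{j,n}:P_j\to\Omega_j$ be the
$n$th basis projection followed by the inclusion of the $n$th summand. Then
$Q_jJ_{j,n}p\to p$ for every $p$.

\begin{lemma}\label{lem:base}
Every thin sequence in $B_j$ or in $P_j$ is compact.
\end{lemma}

\begin{proof}
For $P_j$ and $\Omega_j$ this follows from Lemma~\ref{lem:tight}. Let
$(u_n,w_n)$ be thin in $Y_{ij}$. The same lemma, applied to
$\ell_1(\N\times\Gamma_{ij})$, shows that $(w_n)$ is compact. By the definition
of $Y_{ij}$, each coordinate sequence $(u_n(m))_n$ is then compact in $E_{ij}$.
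Since the $u_n$ have uniformly small tails, $(u_n)$ is compact.
\end{proof}

From now on, $X_j$ denotes the space given by Theorem~\ref{thm:hull} for
$Q_j:B_j\to P_j$. We use disjoint sets of four colours for different $j$.

\begin{proposition}\label{prop:forward}
Every operator $S:P_i\to X_j$ is of the form $T_f+K$ with $f\in F_{ij}$ and $K$
compact. Moreover, $\norm{[T_f]}=\norm{q_{ij}f}$.
\end{proposition}

\begin{proof}
For each $k$, embed $P_k(E_{kj})$ isometrically in a space $G_k$ of the form
$\ell_\infty(\Gamma)$. Extend the natural map $B_j\to P_k(E_{kj})$ to a
contraction $\pi_k:X_j\to G_k$.

Let $(x_n)$ be a bounded block sequence in $P_i$. It is weakly null by
Proposition~\ref{prop:test}. Since $X_j/B_j$ has the Schur property, there are
$y_n\in B_j$ with $\norm{Sx_n-y_n}\to0$. The sequence $(y_n)$ is weakly null,
so its components in the Schur spaces $\Omega_j$ and $\ell_1(\N;F_{kj})$ tend
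to zero in norm. This has two consequences.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each coordinate of $\pi_ky_n$ tends to zero in norm. Thus $\pi_kS$ is
blocked for every $k$.
\item If $\pi_kSx_n\to0$ for every $k$, then $Sx_n\to0$.
\end{enumerate}
By (a) and Theorem~\ref{thm:source}, there is $f\in F_{ij}$ such that
$\pi_k(S-T_f)$ is compact for every $k$. By (b), applied to $S-T_f$, this
operator tends to zero on every bounded block sequence. It is compact by
Proposition~\ref{prop:test}.

The inequality $\norm{[T_f]}\le\norm{q_{ij}f}$ follows by taking the infimum
over all preimages of $q_{ij}f$. Conversely,
$\norm{T_fe_n}\ge\norm{q_{ij}f}$ for every $n$, and $Ke_n\to0$ for every
compact $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify the hypotheses of Proposition~\ref{prop:reduction}. For $i=j$,
condition (C1) is Theorem~\ref{thm:hull}(4). Let $i\ne j$. By
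Theorem~\ref{thm:hull}(2), every bounded sequence in $\ker Q_i$ is a sum of two
sequences which are thin for colours of $X_i$. Their images under an operator
into $X_j$ are compact by Theorem~\ref{thm:hull}(3). This proves (C1).
Condition (C2) follows from Proposition~\ref{prop:forward} and $Q_jT_f=0$.
\end{proof}

\subsection{Structural consequences}

\begin{proof}[Proof of Theorem~\ref{thm:local} and Corollary~\ref{cor:univ}]
Apply Theorem~\ref{thm:main} with $d=1$ and $E_{11}=E$. The map
$(\mu,v)\mapsto\mu[I]+\Theta_{11}(v)$ is a Banach-algebra isomorphism from
$\K\ltimes E$ onto $\Cal(X_1)$. The ideal $\Theta_{11}(E)$ has square zero and
codimension one, so it is the radical. Every nonzero Banach space is isomorphic
to $\K\oplus E$ for a closed hyperplane $E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
Let $A/R$ be the sum of matrix algebras of orders $k_1,\ldots,k_d$. Matrix
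units lift modulo a nilpotent ideal. Choose lifted matrix units $u^i_{rs}\in A$
with $\sum_{i,r}u^i_{rr}=1$, and put $E_{ij}=u^j_{11}Ru^i_{11}$. The map
\[ a\longmapsto\bigl(u^j_{1r}\,a\,u^i_{s1}\bigr)_{(j,r),(i,s)} \]
is a Banach-algebra isomorphism from $A$ onto the algebra of matrices whose
entries of type $(j,i)$ lie in $u^j_{11}Au^i_{11}$. This last space is $E_{ij}$
if $i\ne j$, and $\K u^i_{11}\oplus E_{ii}$ if $i=j$. An operator on a finite
direct sum is compact if and only if all its entries are. By
Theorem~\ref{thm:main}, the matrix algebra is therefore isomorphic to
$\Cal(X_1^{k_1}\oplus\cdots\oplus X_d^{k_d})$. The last assertion follows from
Wedderburn's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ideals}]
The elements of $\K\ltimes E$ outside $E$ are invertible, and every subspace of
$E$ is an ideal. Taking preimages in $\Bcal(X_E)$ gives the lattice
isomorphism. The quotient $\mathcal J/\Kcal(X_E)$ is isometric to the
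corresponding subspace. For the second assertion take $E=\ell_\infty(\kappa)$,
which contains every Banach space of density at most $\kappa$ isometrically.
\end{proof}

An isomorphism of Banach algebras preserves the radical, and an isomorphism
$E\to F$ induces one from $\K\ltimes E$ onto $\K\ltimes F$. This gives a last
consequence.

\begin{corollary}[Faithful coding]
For arbitrary Banach spaces $E$ and $F$, the Banach algebras $\Cal(X_E)$ and
$\Cal(X_F)$ are isomorphic if and only if $E$ and $F$ are isomorphic.
\end{corollary}

\section{Discussion}

\subsection{The role of duality}

In \cite{LS1} the coefficient of an operator is assembled from its restrictions
to finite-dimensional pieces of a predual, and the coefficient space acts
linearly. Here the coefficient is a norm limit in $E$, and only the space
$\ell_1(\Gamma)$ covering $E$ acts linearly. The second component of $T_f$ in
\eqref{eq:Tf} disappears in the Calkin algebra. Its function is to make every
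operator from $P_i$ blocked. Without it, each operator $K:P_i\to E$ would give
a further operator $x\mapsto Kx\otimes e_1$.

\subsection{Size and multiplication}

We have not tried to minimize the density of $X_E$, and the proof does not
decide which Banach spaces are Calkin algebras of separable spaces. It also
uses the square-zero condition in an essential way. Every operator $T_fQ_i$
factors through the separable space $P_i$ and takes values in the kernel of the
next quotient map. A nonzero product would require the coefficients to act on
the transfinite cells as well. By \cite{AA}, some restriction on the
multiplication is necessary. We do not know whether
Corollary~\ref{cor:alg} remains true for nilpotent radicals of higher order.

\end{document}
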